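\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{thmA}{Theorem A}
\newtheorem{theo}{Theorem}
\newtheorem*{theotwo}{Theorem 2}
\newtheorem{coro}{Corollary}
\newtheorem{propo}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diag}{diag}

\title{Factoring quasiconformal mappings of three-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every $K$-quasiconformal mapping of $\R^3$ is a composition of $N(K,\e)$ mappings that are $(1+\e)$-quasiconformal. This solves the quasiconformal factorization problem in dimension three, and shows that the quasiconformal group and the space of quasispheres are path connected in the dilatation metric. The proof rests on a substitute for the measurable Riemann mapping theorem that is valid in every dimension $n\ge3$. As an application we solve the Beltrami system, up to a uniformly small error, for coefficients of small BMO norm.
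\end{abstract}

\section*{Introduction}

A sense-preserving homeomorphism $f\in W^{1,n}_{\rm loc}$ of $\R^n$ is $K$-quasiconformal if the singular values $\lambda_1\ge\dots\ge\lambda_n$ of $Df$ satisfy $\lambda_1^n/K\le\det Df\le K\lambda_n^n$ almost everywhere. Its distortion is recorded by the conformal structure
$$
G_f=(\det Df)^{-2/n}\,Df^{T}Df .
$$

For $n=2$ this carries the same information as the complex dilatation $\mu$, and every $\mu$ with $\|\mu\|_\infty<1$ occurs. Hence any quasiconformal mapping can be deformed to the identity along $t\mu$, $0\le t\le1$. Astala and Zinsmeister \cite{AZ} used this deformation to connect the Bishop--Jones quasicircles. The corresponding question for chord-arc curves motivated the work of Astala and Gonz\'alez \cite{AG} on the Beltrami operator. The oldest consequence of the deformation is the following.

\begin{thmA}[see \cite{L}]
For every $\e>0$, each quasiconformal mapping of the plane is a finite composition of $(1+\e)$-quasiconformal mappings.
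\end{thmA}

For $n\ge3$ the Beltrami system $G_f=G$ is overdetermined and there is no such deformation. The connectivity question then arises already for the class of all quasiconformal mappings, where it amounts to asking whether Theorem~A holds in space. This is an old problem, stated for instance as Conjecture~1.1 in \cite{FM}.

Fletcher and Markovic \cite{FM} factored the $C^1$ diffeomorphisms of the $n$-sphere, with a number of factors that depends on the mapping. In the opposite direction, He and Liu \cite{HL} showed that for $n\ge3$ there need not be a minimal factorization, that is, one in which the dilatations multiply exactly. McMillan \cite{Mc} has recently found indecomposable quasiconformal maps in the setting of manifolds. Our main result answers the question in $\R^3$.

\begin{theo}\label{t1}
For every $K\ge1$ and $\e>0$ there is $N=N(K,\e)$ such that every $K$-quasiconformal mapping $f$ of $\R^3$ can be written as
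$$
f=f_N\circ\dots\circ f_1
$$
with each $f_i$ a $(1+\e)$-quasiconformal mapping of $\R^3$. The dilatations of the partial compositions $f_i\circ\dots\circ f_1$ can be bounded in terms of $K$ alone.
\end{theo}

After a M\"obius transformation the same holds on the sphere $S^3$. Identify mappings that differ by post-composition with a similarity, and define the \emph{dilatation metric} as $\log K(f\circ g^{-1})$. The distance between two quasispheres $f(\R^2)$ and $g(\R^2)$ is the infimum of $\log K(h)$ over the mappings $h$ of $\R^3$ that carry one onto the other.

\begin{coro}\label{c1}
The space of quasiconformal mappings of $\R^3$ is path connected and locally path connected in the dilatation metric. In particular, the space of quasispheres in $\R^3$ is path connected.
\end{coro}

Only the topological part of the proof uses the dimension. Roughly speaking, we call $f$ \emph{smoothable} if it has diffeomorphic approximations at all scales, with scale-invariant bounds, that depend smoothly on the scale and are nearly affine wherever $f$ is. The precise definition is in Section~\ref{s3}.

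\begin{theo}\label{t2}
Let $n\ge3$ and $\e>0$. Every smoothable quasiconformal mapping of $\R^n$ is a finite composition of $(1+\e)$-quasiconformal mappings.
\end{theo}

In place of the measurable Riemann mapping theorem we use a method for solving the Beltrami system approximately in $L^\infty$. Its simplest consequence is the next result. One cannot take $\e=0$ in it, because a smooth conformal structure is in general not locally flat when $n\ge3$.

\begin{theo}\label{t3}
Let $n\ge3$, $K\ge1$ and $\e>0$. There is $\eta>0$ with the following property. Let $G$ be a measurable field of symmetric matrices on $\R^n$, equal to $I$ outside a compact set, with $\det G=1$, $K^{-1}I\le G\le KI$ and $\|G\|_{\rm BMO}\le\eta$. Then $\|G_g-G\|_\infty\le\e$ for some quasiconformal mapping $g$.
\end{theo}

The central point is that the distortion of a mapping can be decreased at \emph{every} point of an open set of small density, at a small cost outside the set. Two mechanisms are combined. The first comes by duality from an argument of De Philippis and Rindler \cite{DR}, and works when the gradient of the distortion function is an invertible matrix. When that gradient is singular we use Iwaniec's discovery \cite{I} that the linear dilatation is not rank-one convex for $n\ge3$, together with corrugations in the manner of Nash and Kuiper \cite{Ku}.

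A corona decomposition, in the sense of \cite{DS}, then splits $f$ into generations, each of small density in the previous one. We undo infinitely many generations at once, and remove the distortion created in one of them before it reaches the next active one. Fletcher and Vellis \cite{FV} also treated widely spaced generations simultaneously, for planar bilipschitz multitwists. The topological part follows the compactness method of Carleson \cite{Ca} and of Tukia and V\"ais\"al\"a \cite{TV}.

Section~\ref{s1} fixes the terminology. Section~\ref{s2} contains the approximate solution of the Beltrami system. Theorem~\ref{t2} is proved in Section~\ref{s3}. In Section~\ref{s4} we show that all quasiconformal mappings of $\R^3$ are smoothable, which gives Theorem~\ref{t1}. Corollary~\ref{c1} and Theorem~\ref{t3} are proved in Section~\ref{s5}.

Constants $C$ may vary from line to line and may always depend on $n$. We write $A\lesssim B$ for $A\le CB$, and $A\simeq B$ if also $B\lesssim A$. Lebesgue measure is denoted by $|E|$. Inequalities between measurable functions are meant almost everywhere.

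\section{Basic facts and definitions}\label{s1}

From now on $n\ge3$, and quasiconformal mappings are defined on all of $\R^n$. We use the following standard facts \cite{V,IM}. A $K$-quasiconformal mapping is quasisymmetric:
$$
\frac{|f(y)-f(x)|}{|f(z)-f(x)|}\le C\max(s^a,s^{1/a}),\qquad s=\frac{|y-x|}{|z-x|},
$$
where $C$ and $a>0$ depend on $K$. Normalized $K$-quasiconformal mappings form a compact family, and the $1$-quasiconformal ones are similarities. Quasiconformal mappings preserve null sets and have an invertible derivative almost everywhere. Two of them have the same derivative at almost every point where they agree. By Gehring's theorem \cite{G}, if $E$ is a measurable subset of a ball or cube $B$, then
\begin{equation}\label{ainf}
C^{-1}\Big(\frac{|E|}{|B|}\Big)^{1/a}\le\frac{|f(E)|}{|f(B)|}\le C\Big(\frac{|E|}{|B|}\Big)^{a}.
\end{equation}

Let $\mathcal P$ be the space of positive definite symmetric matrices of determinant one. Its invariant distance $d(G,H)$ is the Euclidean length of the vector of logarithms of the eigenvalues of $H^{-1}G$. Each invertible matrix $A$ acts isometrically by $A^*G=|\det A|^{-2/n}A^TGA$. We denote by $[G,H]_s$, $0\le s\le1$, the geodesic from $G$ to $H$. Since $\mathcal P$ has nonpositive curvature,
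\begin{equation}\label{conv}
d([G,H]_s,[G',H']_s)\le\max\{d(G,G'),d(H,H')\}.
\end{equation}

A \emph{structure} is a measurable map into $\mathcal P$. Its pull-back is $g^*H(x)=Dg(x)^*H(g(x))$, so that $G_g=g^*I$. Put $\Delta(g)=\|d(G_g,I)\|_\infty$. Then $\Delta(g)\simeq\log K(g)$, and
\begin{equation}\label{dist}
\|d(G_g,G_h)\|_\infty=\Delta(g\circ h^{-1}).
\end{equation}
In particular $\Delta(g^{-1})=\Delta(g)$ and $\Delta(g\circ h)\le\Delta(g)+\Delta(h)$.

For a bounded open set $U$ let $d_U(x)=\dist(x,\R^n\setminus U)$. A structure is \emph{$\Lambda$-regular on $U$} if it is locally Lipschitz there, with local Lipschitz constant at most $\Lambda/d_U$. A quasiconformal mapping $g$ is \emph{$\Lambda$-regular on $U$} if it is $C^2$ there, with $\det Dg>0$ and $d_U|D^2g|\le\Lambda|Dg|$.

A regular mapping is nearly affine on balls $B(x,c\,d_U(x))$ with $c$ small, so quasisymmetry gives $|Dg|\,d_U\simeq d_{g(U)}\circ g$ on $U$. Hence inverses and compositions of regular mappings, and pull-backs of regular structures by them, are regular on the corresponding sets. The new constants depend only on the old ones and on the dilatations. Regularity also passes to open subsets and, by \eqref{conv}, to the structures $[G,H]_s$.

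Let $0<\theta<1$. An open set $E\subset U$ is \emph{$\theta$-thin in $U$} if
$$
|E\cap B|\le\theta|B|\quad\text{for all balls }B=B(x,d_U(x)/2),\ x\in U.
$$
This implies
\begin{equation}\label{thin}
d_E\le\theta^{1/n}d_U .
\end{equation}
If $g$ is $K$-quasiconformal, then $g(E)$ is $C\theta^a$-thin in $g(U)$ for small $\theta$. Indeed, each test ball for $g(U)$ is covered by a bounded number of images of test balls for $U$, all of comparable measure, and \eqref{ainf} applies. If $U_{j+1}$ is $\theta$-thin in $U_j$ for all $j$, then $\bigcap U_j$ has no density point and so has measure zero.

Finally we need mollification at a variable scale. Let $\tilde d_U$ be a regularized distance \cite[Ch.~VI]{St}: it is $1$-Lipschitz, smooth on $U$, and satisfies $d_U/C\le\tilde d_U\le d_U$ and $d_U|D^2\tilde d_U|\le C$. Fix a smooth radial probability density $\phi$ supported in the unit ball. For $0<\gamma\le1/2$ set
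$$
M^\gamma_Uv(x)=\int v\big(x+\gamma\tilde d_U(x)y\big)\phi(y)\,dy,\qquad M_U=M_U^{1/2}.
$$
This function is smooth on $U$ and equals $v$ elsewhere. The operator $M_U^\gamma$ multiplies Lipschitz constants by at most $3/2$. If $v$ is locally Lipschitz, $x\in U$ and $|Dv|\le L$ on $B(x,d_U(x)/2)$, then at $x$
\begin{equation}\label{moll}
|D(M_U^\gamma v)-M_U^\gamma(Dv)|\le C\gamma L,\qquad d_U|D^2M_U^\gamma v|\le C(\gamma)L .
\end{equation}

\section{Approximate solution of the Beltrami system}\label{s2}

We start with the two mechanisms described in the introduction. The compactness argument in the first lemma is that of \cite{DR}. A related Lusin-type statement for singular measures is proved in \cite{DM}.

\begin{lem}\label{l1}
For every $\zeta>0$ there are $C_\zeta,\theta_\zeta>0$ with the following property. If $B$ is a ball of radius $r$ and $E\subset B$ is open with $|E|\le\theta_\zeta|B|$, then there is a Lipschitz vector field $v$ on $\R^n$ such that
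$$
|v|\le\zeta r,\qquad |Dv|\le C_\zeta,\qquad \Div v\ge1\ \text{ on }E.
$$
\end{lem}

\begin{proof}
We may take $B$ to be the unit ball. By exhaustion and the Arzel\`a--Ascoli theorem it suffices to treat compact sets $E$. Suppose then that there are compact sets $E_j\subset B$, with $|E_j|<1/j$, such that no $v\in C_c^\infty$ with $|v|\le\zeta$ and $|Dv|\le j$ has $\Div v\ge1$ on $E_j$.

Separate the divergences of these fields from the open convex set $\{u>1\}$ in $C(E_j)$. This gives a probability measure $w_j$ on $E_j$ with
$$
\Big|\int\Div v\,dw_j\Big|\le\max\{\|v\|_\infty/\zeta,\ \|Dv\|_\infty/j\},\qquad v\in C_c^\infty .
$$
By the Hahn--Banach and Riesz theorems, $\nabla w_j=\mu_j+\Div T_j$, where the measures $\mu_j$ have bounded mass and the masses of the matrix measures $T_j$ tend to zero. After a slight mollification, $w_j,\mu_j,T_j$ belong to $L^1\cap L^\infty$, and $w_j$ is a probability density supported in a subset of $2B$ of measure less than $2/j$. Taking Fourier transforms,
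$$
w_j=\mathcal N*\mu_j+\mathcal RT_j ,
$$
where $\mathcal N(x)=c_nx/|x|^n$ and $\mathcal R$ is a combination of second order Riesz transforms.

By the weak type $(1,1)$ inequality, $\mathcal RT_j\to0$ in measure. Also $w_j\to0$ in measure, and hence so does $\mathcal N*\mu_j$. This last sequence is precompact in $L^1_{\rm loc}$ by the Kolmogorov--Riesz criterion, so it tends to zero in $L^1_{\rm loc}$. Moreover $\mathcal RT_j\to0$ as distributions, because second order Riesz transforms of test functions are bounded. Thus $w_j\to0$ as distributions, which is impossible for probability densities on $2B$.
\end{proof}

For an even integer $p$ and a matrix $A$ with $\det A>0$ and singular values $\lambda_1\ge\dots\ge\lambda_n$, define
$$
\Psi(A)=\frac1p\log\Big(\frac1n\sum\lambda_i^{p}\Big)+\frac1p\log\Big(\frac1n\sum\lambda_i^{-p}\Big).
$$
This function is smooth and invariant under multiplication by conformal matrices on either side. It approximates the logarithm of the linear dilatation:
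\begin{equation}\label{psi}
\log(\lambda_1/\lambda_n)-\tfrac2p\log n\le\Psi(A)\le\log(\lambda_1/\lambda_n).
\end{equation}
We regard $D\Psi(A)$ as a matrix by means of the product $\langle S,X\rangle=\operatorname{tr}(S^TX)$. Thus $\langle S,a\otimes b\rangle=a\cdot Sb$.

\begin{lem}\label{l2}
Let $c>0$, and let $p$ be large enough in terms of $c$ and $n$. If $c\le\Psi(A)\le2c$ and $S=D\Psi(A)$ is singular, then there are $a,b\in\R^n$ such that
$$
Sb\ne0,\qquad a\cdot Sb=0,\qquad D^2\Psi(A)(a\otimes b,a\otimes b)<0 .
$$
\end{lem}

\begin{proof}
Take $p\ge(2/c)\log n$. We may assume that $A=\diag(\lambda_i)$ with $\lambda_n=1$, and then $e^c\le\lambda_1\le e^{3c}$. Write $\Psi=\psi(\log\lambda_1,\dots,\log\lambda_n)$. Then $S=\diag(s_i/\lambda_i)$, where
$$
s_i=\partial_i\psi=\alpha_i-\beta_i,\qquad \alpha_i=\frac{\lambda_i^p}{\sum_l\lambda_l^p},\qquad\beta_i=\frac{\lambda_i^{-p}}{\sum_l\lambda_l^{-p}} .
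$$
Note that $\alpha_i\beta_i\le e^{-cp}$ and $\alpha_1,\beta_n\ge1/n$. For large $p$ this gives $s_1\ge1/(2n)$ and $s_n\le-1/(2n)$.

By hypothesis $s_j=0$ for some $j$, so $\alpha_j=\beta_j\le e^{-cp/2}$. Consequently $\lambda_j/\lambda_1$ and $\lambda_n/\lambda_j$ are at most $n^{1/p}e^{-c/2}\le e^{-c/3}$. Differentiating $\alpha_i-\beta_i$ we also find, for all $i$ and $l$,
\begin{equation}\label{hess}
|\partial_i\partial_l\psi|\le2p,\qquad|\partial_j\partial_l\psi|\le2pe^{-cp/2}.
\end{equation}

Let $\sigma=p^{-2}$ and $\xi_i=(\sigma\lambda_i/|s_i|)^{1/2}$ for $i=1,n$. Put
$$
a=e_j+\xi_1e_1+\xi_ne_n,\qquad b=e_j-\xi_1e_1-\xi_ne_n,\qquad X=a\otimes b .
$$
Then $Sb\neq0$ and $a\cdot Sb=-\sigma+\sigma=0$. Passing from $A$ to $A+tX$ changes only the block with indices $1,j,n$, whose singular values are separated. By second order perturbation theory they become
$$
\lambda_i(t)=\lambda_i+tX_{ii}+t^2\sum_{l\in\{1,j,n\}\setminus\{i\}}\Big(\frac{(X_{il}+X_{li})^2}{4(\lambda_i-\lambda_l)}+\frac{(X_{il}-X_{li})^2}{4(\lambda_i+\lambda_l)}\Big)+O(t^3).
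$$
For $i=1,n$ we have $X_{ij}=-X_{ji}=\xi_i$, while $X_{11},X_{nn},X_{1n},X_{n1}$ are $O(\sigma)$. For these $i$, the coefficient of $t$ in $\log\lambda_i(t)$ is therefore $O(\sigma)$, and the coefficient of $t^2$ is $\sigma|s_i|^{-1}(\lambda_i+\lambda_j)^{-1}+O(\sigma^2)$. Using $s_j=0$ and \eqref{hess}, the coefficient of $t^2$ in $\Psi(A+tX)$ is
$$
\sigma\Big(\frac1{\lambda_1+\lambda_j}-\frac1{\lambda_n+\lambda_j}\Big)+O\big(p\sigma^2+pe^{-cp/2}\big),
$$
with constants depending only on $c$ and $n$. This is negative for large $p$.
\end{proof}

For the rest of the section fix $0<\e\le1$, put $c=\e/(8\sqrt n)$, and fix $p\ge(2/c)\log n$ as in Lemma~\ref{l2}. For $H\in\mathcal P$ let $W(A,H)=\Psi(AH^{-1/2})$. This depends only on the eigenvalues of $H^{-1}G$, where $G=A^*I$, and we also denote it by $\Psi(G,H)$. It vanishes for $G=H$ and is invariant under simultaneous pull-back. By the minimax principle it is $1$-Lipschitz in $H$. By \eqref{psi},
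\begin{equation}\label{3c}
\Psi(G,H)\le3c\quad\Longrightarrow\quad d(G,H)\le\e .
\end{equation}

\begin{propo}\label{p1}
Given $k>0$ there is $\delta=\delta(k,\e)\in(0,c)$, and given also $\Lambda\ge1$ there is $\theta>0$, such that the following holds. Let the quasiconformal mapping $g$ and the structure $H$ be $\Lambda$-regular on $U$, with $d(H,I)\le k$ and $\Psi(G_g,H)\le2c$ on $U$. Let $E$ be $\theta$-thin in $U$. Then there is a quasiconformal mapping $\tilde g$, equal to $g$ off $U$ and $1$-regular on $E$, such that
$$
\Psi(G_{\tilde g},H)\le3c\ \text{ on }U,\qquad\Psi(G_{\tilde g},H)\le2c-\delta\ \text{ on }E .
$$
\end{propo}

\begin{proof}
In this proof $C$ depends only on $k$ and $\e$, and derivatives of $W$ are taken in its first variable. Consider the compact set of pairs $(A,H)$ with $|A|=1$, $d(H,I)\le k$ and $c\le W(A,H)\le2c$. Each such pair, with $S=DW(A,H)$, is of one of two types:
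\begin{itemize}
\item[(I)] $|S^{-1}|\le C$;
\item[(II)] there are vectors $a,a',b$, with $|b|=1$ and $|a|,|a'|\le C$, such that $a\cdot Sb=0$, $a'\cdot Sb=1$ and $D^2W(A,H)(a\otimes b,a\otimes b)=-4$.
\end{itemize}
For a single pair this is Lemma~\ref{l2}. The constant is uniform because both conditions persist nearby; in (II), project $a$ onto $(Sb)^\perp$ and rescale it.

We shall fix an amplitude $t=t(k,\e)$, then a small $\gamma$ and a large $\omega$, and finally $\theta$. The symbol $o(1)$ denotes quantities that tend to zero uniformly with $\gamma\Lambda+\omega^{-1}+\theta^{1/n}/\gamma$.

Take a locally finite Whitney covering of $U$ by balls $B_i=B(x_i,r_i)$, $r_i=\gamma d_U(x_i)$, and functions $\chi_i\in C_c^\infty(B_i)$ with $\sum\chi_i^2=1$ on $U$ and $|D^l\chi_i|\le Cr_i^{-l}$ for $l\le2$. Give the balls colours $m_i\in\{1,\dots,m(n)\}$ so that balls of the same colour are disjoint. Put
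$$
L_i=|Dg(x_i)|,\quad A_i=Dg(x_i)/L_i,\quad H_i=H(x_i),\quad S_i=DW(A_i,H_i).
$$
Discard the indices with $W(A_i,H_i)<c$, and divide the others into two classes I and II according to their type. At a point $x\in U$ write $L=|Dg(x)|$, $A=Dg(x)/L$ and $S=DW(A,H(x))$. If $x\in2B_i$, then $L/L_i$, $A$, $H(x)$ and $S$ differ from $1$, $A_i$, $H_i$ and $S_i$ by $o(1)$.

\medskip\noindent\emph{Balls of type I.} If $\theta\le(2\gamma)^n\theta_\zeta$, Lemma~\ref{l1} gives a field $v_i$ for $E\cap B_i$. Set
$$
w=-\sum_{i\in\rm I}L_i\chi_i^2\,(S_i^{T})^{-1}v_i,\qquad u_0=M_E^{\gamma_0}w .
$$
Since $\langle S_i,(S_i^T)^{-1}Dv_i\rangle=\Div v_i$, on $E$ we have
$$
\langle S,Dw\rangle/L\le-\sum_{i\in\rm I}\chi_i^2+C\zeta+o(1).
$$
The mollification averages over balls contained in $E$. By \eqref{thin}, on each of them $S$, $\log L$ and $\chi_i$ oscillate by $o(1)$. Fix $\zeta$ and then $\gamma_0$ small, in terms of $k$ and $\e$. Then $|Du_0|\le CL$ on $U$, and \eqref{moll} gives
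\begin{equation}\label{u0}
\langle S,Du_0\rangle/L\le-\sum_{i\in\rm I}\chi_i^2+\frac14+o(1),\qquad d_E|D^2u_0|\le CL\qquad\text{on }E .
\end{equation}

\noindent\emph{Balls of type II.} Here all indices belong to II. Let $a_i,a_i',b_i$ be the vectors in (II), and put
$$
X_i=a_i\otimes b_i,\quad q_{ij}=D^2W(A_i,H_i)(X_i,X_j),\quad\omega_i=\omega^{m_i}/r_i,\quad\vartheta_i(x)=\omega_i\,b_i\cdot x .
$$
Define
\begin{align*}
u_1&=\sum_i\frac{L_i}{\omega_i}\chi_i\sin\vartheta_i\;a_i,\\
u_2&=\sum_i\frac{L_i}{\omega_i}\chi_i\Big(\frac12\chi_i\sin2\vartheta_i-\sum_{j:\,m_j<m_i}q_{ij}\chi_j\cos\vartheta_j\sin\vartheta_i\Big)a_i' .
\end{align*}
If $B_i$ meets $B_j$ and $m_j<m_i$, then $\omega_j/\omega_i\le C/\omega$. So, up to $o(1)L$, only $\vartheta_i$ needs to be differentiated in the $i$th term of either sum. In particular
$$
Du_1/L=\sum_i\chi_i\cos\vartheta_i\,X_i+o(1),\qquad\langle S,Du_1\rangle/L=o(1).
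$$
Write $\Sigma=\sum_{m_j<m_i}q_{ij}\chi_i\chi_j\cos\vartheta_i\cos\vartheta_j$. Since $q_{ii}=-4$,
\begin{align*}
\tfrac12D^2W(A,H)(Du_1,Du_1)/L^2&=-2\sum_i\chi_i^2\cos^2\vartheta_i+\Sigma+o(1),\\
\langle S,Du_2\rangle/L&=\sum_i\chi_i^2\cos2\vartheta_i-\Sigma+o(1).
\end{align*}
These two expressions add up to $-\sum_{i\in\rm II}\chi_i^2+o(1)$.

\medskip\noindent\emph{The new mapping.} Let $u=tu_1+t^2(u_0+u_2)$ on $U$ and $u=0$ elsewhere, and put $\tilde g=g+u$. On $U$ we have $|Du|\le CtL$ and $|(Dg)^{-1}|\le C/L$. On $B_i$ we have $|u|\lesssim r_iL_i\lesssim d_{g(U)}\circ g$, because $g$ is nearly affine on $2B_i$. Hence $u\circ g^{-1}$ is continuous, and is $Ct$-Lipschitz on all of $\R^n$. For small $t$ the mapping $\tilde g=(\id+u\circ g^{-1})\circ g$ is therefore quasiconformal, and
\begin{equation}\label{crude}
W(D\tilde g,H)\le W(Dg,H)+Ct\le3c\quad\text{on }U .
\end{equation}

Let $x\in E$. If $W(Dg,H)\ge3c/2$ at $x$, then no ball containing $x$ was discarded. Taylor's formula and the estimates above give
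$$
W(D\tilde g,H)=W(A+Du/L,H)\le2c-\tfrac34t^2+Ct^3+o(1).
$$
Fix $t$ small, put $\delta=t^2/2$, and then make $o(1)$ small. The right side is then at most $2c-\delta$. If instead $W(Dg,H)<3c/2$ at $x$, the same bound follows from \eqref{crude}. Finally, \eqref{thin} and \eqref{u0} give
$$
d_E|D^2\tilde g|\le C\big(\theta^{1/n}(\Lambda+\omega^{m(n)}/\gamma)+t^2\big)L\le|D\tilde g|\quad\text{on }E,
$$
provided that $t$, and at the end $\theta$, are small enough.
\end{proof}

It is essential that $\delta$ does not depend on $\Lambda$, and that the regularity constant returns to $1$. This allows us to iterate, moving the target structure by $\delta$ at each step. In the next statement $\psi_j$ is a chart in which the $j$th target is regular, and $\tau_j$ permits a change of chart.

\begin{propo}\label{p2}
Given $k>0$ there is $\delta=\delta(k,\e)>0$, and given also $\Lambda\ge1$ there is $\theta>0$, such that the following holds. Let $U_0\supset U_1\supset\cdots$ be bounded open sets, each $\theta$-thin in the preceding one. Let $H_j$ be structures on $U_j$ with $d(H_j,I)\le k$, and let $g_0,\psi_j,\tau_j$ be quasiconformal mappings with $\Delta\le k$. Assume that:
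\begin{enumerate}
\item[(i)] $(\psi_j^{-1})^*H_j$ is $\Lambda$-regular on $\psi_j(U_j)$ for $j\ge0$;
\item[(ii)] for $j\ge1$, $\tau_j=\id$ off $U_j$, the mapping $\psi_{j-1}\circ\tau_j\circ\psi_j^{-1}$ is $\Lambda$-regular on $\psi_j(U_j)$, and $d(\tau_j^*H_{j-1},H_j)\le\delta$ on $U_j$;
\item[(iii)] $g_0\circ\psi_0^{-1}$ is $\Lambda$-regular on $\psi_0(U_0)$, and $d(G_{g_0},H_0)\le\delta$ on $U_0$.
\end{enumerate}
Then there is a quasiconformal mapping $g$, equal to $g_0$ off $U_0$, such that $d(G_g,H_j)\le\e$ on $U_j\setminus U_{j+1}$ for every $j$.
\end{propo}

\begin{proof}
Take $\delta$ from Proposition~\ref{p1} with $2k$ in place of $k$. We construct mappings $g_j$, with $\Delta(g_j)\le k+\e$, such that $\Psi(G_{g_j},H_j)\le2c$ on $U_j$ and $g_j\circ\psi_j^{-1}$ is $\Lambda'$-regular on $\psi_j(U_j)$. Here $\Lambda'\ge\Lambda$ will depend only on $k$ and $\Lambda$. The case $j=0$ is (iii).

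Given $g_j$, apply Proposition~\ref{p1} to $g_j\circ\psi_j^{-1}$, the structure $(\psi_j^{-1})^*H_j$, and the sets $\psi_j(U_{j+1})\subset\psi_j(U_j)$. This is possible if $\theta$ is small in terms of $k,\e,\Lambda'$. Composing the result with $\psi_j$, we obtain $\tilde g_j$, equal to $g_j$ off $U_j$. By \eqref{3c},
$$
d(G_{\tilde g_j},H_j)\le\e\ \text{ on }U_j,\qquad\Psi(G_{\tilde g_j},H_j)\le2c-\delta\ \text{ on }U_{j+1}.
$$
Put $g_{j+1}=\tilde g_j\circ\tau_{j+1}$. Since $\tau_{j+1}$ preserves $U_{j+1}$, condition (ii) gives $\Psi(G_{g_{j+1}},H_{j+1})\le2c$ on that set. It follows that $\Delta(g_{j+1})\le k+\e$. Moreover
$$
g_{j+1}\circ\psi_{j+1}^{-1}=(\tilde g_j\circ\psi_j^{-1})\circ(\psi_j\circ\tau_{j+1}\circ\psi_{j+1}^{-1})
$$
is the composition of a $1$-regular and a $\Lambda$-regular mapping. This determines $\Lambda'$, independently of $j$.

For $i>j$ we have $g_i=\tilde g_j$ off $U_{j+1}$. Any subsequential limit of the $g_i$ therefore has the required properties.
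\end{proof}

\section{Smoothability implies factorization}\label{s3}

Let $f$ be $K$-quasiconformal and put $L(x,t)=t^{-1}\diam f(B(x,t))$. A \emph{smoothing} of $f$ is a smooth map $\Phi\colon\R^n\times(0,\infty)\to\R^n$ with the following two properties, where $\nabla$ is the derivative in $(x,t)$ and $L=L(x,t)$.
\begin{itemize}
\item[(S1)] $|\Phi(x,t)-f(x)|\le C_0tL$, \ $|\nabla\Phi|+t|\nabla^2\Phi|\le C_0L$, \ and $\det D_x\Phi\ge L^n/C_0$.
\item[(S2)] For each $\e>0$ there is $\eta=\eta(\e)>0$ such that, whenever $A$ is affine and $|f-A|\le\eta tL(x,t)$ on $B(x,t/\eta)$,
$$
|D_x\Phi(x,t)-DA|+|\partial_t\Phi(x,t)|\le\e L(x,t).
$$
\end{itemize}
We call $f$ \emph{smoothable} if it has a smoothing, and we refer to $n$, $K$, $C_0$ and the function $\eta$ as the \emph{data}. The number $k_\Phi=\sup d((D_x\Phi)^*I,I)$ is bounded in terms of the data. We prove Theorem~\ref{t2} in the following quantitative form.

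\begin{theotwo}
Let $\Phi$ be a smoothing of $f$ and let $0<\e\le1$. There are quasiconformal mappings $\id=h_0,h_1,\dots,h_N=f$ such that
$$
\Delta(h_{\nu+1}\circ h_\nu^{-1})\le\e,\qquad\Delta(h_\nu)\le C(n)(k_\Phi+\e),
$$
where $N$ depends only on $\e$ and the data.
\end{theotwo}

In this section all constants may depend on the data. Set $\Phi(x,0)=f(x)$ and $D_x\Phi(x,0)=Df(x)$. By (S2), $D_x\Phi(x,t)\to Df(x)$ as $t\to0$ wherever $f$ has an invertible derivative. We first check that $f$ can be smoothed at a variable scale.

\begin{lem}\label{l3}
Let $\kappa$ be small, and let $r\ge0$ be a $3\kappa$-Lipschitz function that vanishes off a bounded open set $U$. Then $F(x)=\Phi(x,r(x))$ is quasiconformal, and
$$
|F-f|\le\tfrac12d_{f(U)}\circ f,\qquad DF(x)=(I+O(\kappa))\,D_x\Phi(x,r(x)).
$$
\end{lem}

\begin{proof}
It suffices to take $U=\{r>0\}$. As $r\le3\kappa d_U$, the first inequality follows from (S1) and quasisymmetry. It shows that $F(U)\subset f(U)$, and that
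\begin{equation}\label{off}
|F(y)-f(y)|\le\tfrac12|f(y)-f(x)|\qquad\text{for }x\notin U,\ y\in\R^n .
\end{equation}
Thus $F$ is continuous. Near a point $x\in U$, it differs from the linear map $D_x\Phi(x,r(x))$ by a map with Lipschitz constant $C\kappa L(x,r(x))$. So $F$ is a sense-preserving local homeomorphism on $U$, with bounded metric dilatation there.

Since $F=f$ off $U$, the map $F$ has degree one. Each point of $f(U)$ has all its preimages in $U$, and hence has exactly one. Therefore $F$ is a homeomorphism of $\R^n$. By \eqref{off} its metric dilatation is bounded off $U$ as well, so $F$ is quasiconformal. The formula for $DF$ follows from the chain rule on $U$, and from $F=f$ elsewhere.
\end{proof}

Let $Q(x,t)$ be the dyadic cube containing $x$ whose side satisfies $\ell(Q)/2<t\le\ell(Q)$. The next lemma is a corona decomposition of $\Phi$.

\begin{lem}\label{l4}
Let $\sigma>0$ and let $R$ be a power of $2$. There is a family $\mathcal B$ of dyadic cubes such that
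\begin{equation}\label{carl}
\sum_{Q\in\mathcal B,\ Q\subset Q_0}|Q|\le C(\sigma)|Q_0|\quad\text{for every dyadic cube }Q_0,
\end{equation}
with the following property. If $J\subset(0,R]$ is an interval and $Q(x,t)\notin\mathcal B$ for all $t\in J$, then
$$
|\partial_t\Phi(x,t)|+|D_x\Phi(x,s)-D_x\Phi(x,t)|\le\sigma L(x,t),\qquad s,t\in J .
$$
\end{lem}

\begin{proof}
We consider only cubes of side at most $R$. Let $L_Q=\diam f(Q)/\ell(Q)$, and let $A_Q$ be the mean of $Df$ over $Q$. Call $Q$ \emph{flat} if $|f-A|\le\lambda^{-1}\ell(Q)L_Q$ on $\lambda Q$ for some affine $A$. In that case integration by parts gives $|A_Q-DA|\le CL_Q/\lambda$. Let $\sigma_1$ be small. By (S2) we can fix $\lambda$ so large that
$$
|D_x\Phi(x,t)-A_Q|+|\partial_t\Phi(x,t)|\le\sigma_1L_Q\quad\text{whenever }Q=Q(x,t)\text{ is flat}.
$$
In particular $|A_Q|\simeq L_Q$ for flat cubes.

Declare the cubes of side $R$ to be stopping cubes. The successors of a stopping cube $P$, which are again stopping cubes, are the maximal $Q\subset P$ with $|A_Q-A_P|>\sigma_1L_Q$. Let $\mathcal B$ consist of the stopping cubes and the cubes that are not flat.

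If $J$ is as in the statement, the cubes $Q=Q(x,t)$, $t\in J$, are flat and have the same smallest stopping ancestor $P$. They satisfy $|A_Q-A_P|\le\sigma_1L_Q$, whence $L_Q\simeq|A_P|$. This gives the required estimate if $\sigma_1$ is small enough.

To prove \eqref{carl}, consider the maximal cubes $Q\subset Q_0$ with $L_Q<bL_{Q_0}$. As $L_Q^n\simeq|f(Q)|/|Q|$, their images have total measure at most $Cb^n|f(Q_0)|$. By \eqref{ainf} we can fix $b>0$ so that they cover at most half of $Q_0$. Iterating inside them, we see that it suffices to bound the part of the sum where $L_Q\ge bL_{Q_0}$.

H\"older's inequality gives $\int_{2\lambda Q_0}|Df|^2\le C(\lambda)L_{Q_0}^2|Q_0|$. By orthogonality of martingale differences,
$$
\sum|A_Q-A_P|^2|Q|\lesssim\int_{Q_0}|Df|^2,
$$
where the sum is over the stopping cubes $P\subset Q_0$ and their successors $Q$. This controls the stopping cubes, apart from the maximal ones in $Q_0$, which are disjoint.

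If $Q$ is not flat, compactness of normalized quasiconformal mappings gives
$$
\ell(Q)^{-2}\inf_{A\text{ affine}}\int_{\lambda Q}|f-A|^2\ge c(\lambda)L_Q^2|Q| .
$$
For a function $u\in W^{1,2}(\R^n)$ in place of $f$, the sum of the left sides over all dyadic cubes is at most $C(\lambda)\int|Du|^2$, by Dorronsoro's theorem \cite{Do}. Apply this to $f-f(x_0)$, with $x_0\in Q_0$, multiplied by a cutoff that equals $1$ on $\lambda Q_0$ and is supported in $2\lambda Q_0$. This controls the remaining cubes.
\end{proof}

We can now approach $f$ by an infinite sequence of small steps, supported on sets that become thinner at a definite rate.

\begin{lem}\label{l5}
For small $\kappa$ there is $\Lambda_0=\Lambda_0(\kappa)$ such that for all $\e',\theta\in(0,1)$ there is an integer $M$ with the following property. For every ball $U_0$ there are open sets $U_0\supset U_1\supset\cdots$, each $\theta$-thin in the preceding one, and quasiconformal mappings $F_0,F_1,\dots$ such that:
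\begin{enumerate}
\item[(a)] $\Delta(F_i)\le k_\Phi+C\kappa$ and $|DF_{i+1}-DF_i|\le C\kappa|DF_i|$;
\item[(b)] if $i\le jM$, then $F_i$ is $\Lambda_0$-regular on $U_j$;
\item[(c)] if $i\ge jM$, then $|F_i-f|\le\frac12d_{f(U_j)}\circ f$ and $|F_{i+1}-F_i|\le\e'd_{f(U_j)}\circ f$. In particular $F_i=f$ off $U_j$.
\end{enumerate}
The constant $C$ depends only on the data.
\end{lem}

\begin{proof}
Take $\mathcal B$ from Lemma~\ref{l4}, with $\sigma$ much smaller than $\kappa$ and $\e'$, and with $R$ larger than the radius of $U_0$. Suppose that $U=U_j$ has been constructed. Put $\rho_0=\kappa d_U$ and
$$
\rho_{i+1}(x)=\sup\big\{(t-\kappa|x-y|)_+:\ Q(y,t)\in\mathcal B,\ 0<t\le\rho_i(y)/2\big\},
$$
with $\sup\emptyset=0$. These functions are $\kappa$-Lipschitz, they satisfy $\rho_{i+1}\le\rho_i/2$, and
\begin{equation}\label{free}
Q(x,t)\notin\mathcal B\quad\text{for }\rho_{i+1}(x)<t\le\rho_i(x)/2 .
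\end{equation}
We claim that $E=\{\rho_q>0\}$ is $\theta$-thin in $U$ if $q=q(\kappa,\sigma,\theta)$ is large.

Let $x\in E$. For $1\le i\le q$ choose a pair $(y_i,t_i)$, admissible in the definition of $\rho_i$, with $t_i-\kappa|x-y_i|\ge\rho_i(x)/2>0$. Then $t_i\le\rho_i(y_i)\le2t_i$. If two indices $i<l$ give the same cube $Q(y_i,t_i)$, of side $\ell$, then
$$
\ell/2<t_l\le2^{i-l}\rho_i(y_l)\le2^{i-l}(2\ell+\kappa\sqrt n\,\ell)\le3\cdot2^{i-l}\ell,
$$
so $l-i\le2$. We have thus found at least $q/3$ different cubes $Q\in\mathcal B$ with $x\in(3/\kappa)Q$. Also $2t_i\le\kappa d_U(y_i)\le\kappa d_U(x)+t_i$, so $t_i\le\kappa d_U(x)$. Hence, if $x$ lies in $B=B(x_0,d_U(x_0)/2)$, these cubes are contained in $6B$. By \eqref{carl} and Chebyshev's inequality, $|E\cap B|\le C(\kappa,\sigma)|B|/q$. This proves the claim, and we set $U_{j+1}=E$.

Next put $\bar\rho_i=\max(\rho_i,\kappa d_E)$ and
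$$
r_0=2M_U(\kappa d_U),\qquad r_i=2M_E\bar\rho_i\quad(1\le i\le q).
$$
These functions are $3\kappa$-Lipschitz and $\bar\rho_i\le r_i\le3\bar\rho_i$. Since $\rho_q\le\kappa d_E$, we have $r_q=2M_E(\kappa d_E)$, which is the initial function of the next stage. Interpolate linearly from each $r_i$ to $r_{i+1}$ in $q'$ equal steps, and let $M=qq'$. The resulting functions $r$ define $F_{jM},\dots,F_{(j+1)M}$ through the formula $\Phi(x,r(x))$.

On $E$ each of these functions is smooth, with $r\ge\kappa d_E$ and $d_E|D^2r|\le C$. The function $r_0$ has the same properties relative to $U$. By (S1) this gives (b). The first assertions of (a) and (c) follow from Lemma~\ref{l3}.

For the remaining assertions, let $s'\le s$ be the values at $x$ of two consecutive functions between $r_i$ and $r_{i+1}$. We may assume that $s'<s$. We have $s'\ge\bar\rho_{i+1}(x)$ and $s-s'\le3\bar\rho_i(x)/q'$. We assert that, for almost every $x$,
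\begin{equation}\label{step}
|D_x\Phi(x,s)-D_x\Phi(x,s')|+s^{-1}|\Phi(x,s)-\Phi(x,s')|\le C(\sigma+1/q')L(x,s).
\end{equation}
If $s\ge\bar\rho_i(x)/2$, then $s-s'\le6s/q'$ and \eqref{step} follows from (S1). Otherwise $\bar\rho_i(x)>2\kappa d_E(x)$, so $\bar\rho_i(x)=\rho_i(x)$. By \eqref{free}, Lemma~\ref{l4} then applies to $J=(s',s)$. It gives \eqref{step}, because $\int_0^sL(x,t)\,dt\lesssim sL(x,s)$ by quasisymmetry.

Finally $sL(x,s)\lesssim d_{f(U)}(f(x))$, as $s\le3\kappa d_U(x)$. For large $q'$, the estimate \eqref{step} and Lemma~\ref{l3} complete the proof of (a) and (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
We cut the sequence $F_i$ into blocks of equal length and move through all the blocks at the same time. The parameters are chosen in the following order.

First take $\kappa$ so small that $C\kappa\le\e/2$ for the constants $C$ in Lemma~\ref{l5}(a) and in \eqref{close} below, which depend only on the data. Let $k_1=k_\Phi+\e$, so that $\Delta(F_i)\le k_1$. Take $k\ge3k_1$ depending only on the data, take $\delta(k,\e)$ from Proposition~\ref{p2}, and fix an integer $m\ge k/\delta$. All regularity constants below will be bounded by some $\Lambda$ that depends only on $k$ and $\Lambda_0(\kappa)$. Take $\theta$ from Proposition~\ref{p2} for this $\Lambda$, and put $\e'=\e/(4\Lambda)$. Now apply Lemma~\ref{l5} to a ball $U_0=B(0,R)$, and set
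$$
V_l=U_{lm},\qquad b_l=lmM\qquad(l\ge0).
$$

Fix an integer $0\le\nu\le mM$, and define
$$
\varphi_l=F_{b_l+\nu},\qquad T_0=\id,\qquad T_l=\varphi_{l-1}\circ F_{b_l}^{-1}\quad(l\ge1).
$$
By (c), both $\varphi_l$ and $F_{b_l}$ agree with $f$ off $V_l$, and so they map $V_l$ onto $f(V_l)$. By (b), $T_l$ is regular on $f(V_l)$. Also $\Delta(T_l)\le2k_1$. The mapping $T_l$ is the discrepancy left by stopping early in the previous block, and we fade it out in $m$ steps. For $j=lm+i$ with $0\le i<m$, put
$$
\psi_j=\varphi_l,\qquad\hat H_j=[G_{T_l},I]_{i/m},\qquad H_j^\nu=\varphi_l^*\hat H_j .
$$
Let $\tau_{lm}=F_{b_l}^{-1}\circ\varphi_l$ for $l\ge1$, let $\tau_j=\id$ for the other indices, and let $g_0=\varphi_0$.

These data satisfy the hypotheses of Proposition~\ref{p2}. We have $d(H^\nu_j,I)\le3k_1$, and (i) and (iii) are immediate. In (ii), the mapping $\psi_{j-1}\circ\tau_j\circ\psi_j^{-1}$ is either $\id$ or $T_l$. Within a block, consecutive structures are at distance at most $2k_1/m\le\delta$. At the start of a block, $H^\nu_{lm-1}$ is within $\delta$ of $G_{\varphi_{l-1}}$, and
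$$
\tau_{lm}^*G_{\varphi_{l-1}}=G_{T_l\circ\varphi_l}=H_{lm}^\nu .
$$
Let $H^\nu$ be the structure equal to $H_j^\nu$ on $U_j\setminus U_{j+1}$ and to $G_f$ off $U_0$. We conclude that $H^\nu$ is within $\e$ of the structure of a quasiconformal mapping.

Let us compare $H^\nu$ with $H^{\nu+1}$. Three things change. By (a), \eqref{conv} and \eqref{dist}, the structure $\hat H_j$ moves by at most $C\kappa$. By (a), the matrix $D\varphi_l(x)$ is multiplied by $I+O(\kappa)$. By (c), the point $\varphi_l(x)$ moves by at most $\e'\varrho$ inside the closed ball of radius $\varrho/2$ about $f(x)$, where $\varrho=d_{f(V_l)}(f(x))$; on that ball $\hat H_j$ is $2\Lambda/\varrho$-Lipschitz. Altogether,
\begin{equation}\label{close}
d(H^\nu,H^{\nu+1})\le C\kappa+2\Lambda\e'\le\e .
\end{equation}

For $\nu=mM$ all the $T_l$ are the identity, and $\varphi_l=F_{b_{l+1}}$ equals $f$ off $V_{l+1}$. Hence $H^{mM}=G_f$.

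For $\nu=0$ all the $\tau_j$ are the identity, and $H^0_j$ is itself regular on $U_j$, by (b). So, by \eqref{conv}, Proposition~\ref{p2} also applies to the structures $[G_{F_0},H_j^0]_s$ for each $s\in[0,1]$, now with $\psi_j=\tau_j=\id$ and $g_0=F_0$. Thus each structure $[G_{F_0},H^0]_s$ is within $\e$ of the structure of a quasiconformal mapping. We let $s$ go from $0$ to $1$ in steps of size at most $\e/k$.

Joining the two families and using \eqref{dist}, we obtain mappings $F_0=h_0,h_1,\dots,h_{N}=f$ with
$$
\Delta(h_{\nu+1}\circ h_\nu^{-1})\le3\e,\qquad\Delta(h_\nu)\le3k_1+\e,
$$
where $N$ does not depend on $R$. Normalize the $h_\nu$ by post-composition with similarities, and let $R\to\infty$ along a sequence for which they all converge. The two bounds persist up to a factor $C(n)$. Since $|D^2F_0|\le2\Lambda_0R^{-1}|DF_0|$ on $B(0,R/2)$, the limit of $h_0$ is an affine map $A$. It is joined to the identity, in boundedly many further steps, by linear maps with structures $[I,G_A]_s$. Replacing $\e$ by $\e/C(n)$ finishes the proof.
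\end{proof}

\section{Smoothability in dimension three}\label{s4}

Theorem~\ref{t1} follows from the quantitative form of Theorem~\ref{t2} and the next result.

\begin{propo}\label{p3}
Every $K$-quasiconformal mapping of $\R^3$ has a smoothing whose data depend only on $K$.
\end{propo}

We need three classical theorems from topology.
\begin{itemize}
\item[(T1)] A homeomorphism of $\R^3$ that is a diffeomorphism near a closed set $X$ is a uniform limit of diffeomorphisms that agree with it near $X$. This is due to Moise, Bing and Munkres \cite{Mu}. In this form it is also contained in \cite[Theorem~1.1]{P}, applied to the involution that exchanges two copies of $\R^3$ by the given homeomorphism.
\item[(T2)] Let $X$ be a compact subset of an open set $O\subset\R^3$ and let $\alpha>0$. Every embedding $O\to\R^3$ sufficiently close to the inclusion agrees on $X$ with a homeomorphism of $\R^3$ that moves no point by more than $\alpha$. This is a standard consequence of \cite[Theorem~5.1]{EK}.
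\item[(T3)] A diffeomorphism of an open $3$-ball with compact support is smoothly isotopic to the identity by an isotopy with compact support \cite{Ce}.
\end{itemize}
Let $\mathcal Q$ be the compact family of $K$-quasiconformal mappings of $\R^3$ with $f(0)=0$ and $L(0,1)=1$.

\begin{lem}\label{l6}
Let $X$ be a compact subset of an open set $O\subset(-2,2)^3$, both possibly empty, and let $\alpha>0$. There is $\beta>0$ with the following property. If $f\in\mathcal Q$ and $h\colon O\to\R^3$ is smooth, with $\det Dh>0$ and $|h-f|\le\beta$, then there is a sense-preserving diffeomorphism $\tilde h$ of $\R^3$ with $\tilde h=h$ on $X$ and $|\tilde h-f|<\alpha$ on $[-2,2]^3$.
\end{lem}

\begin{proof}
Choose open sets $X\subset O_1\Subset O_2\Subset O_3\Subset O$. For small $\beta$, the sense-preserving local homeomorphism $e=f^{-1}\circ h$ is close to the inclusion, uniformly in $f\in\mathcal Q$. Its degree on $O_3$ over each point of $e(O_2)$ is then one, so $e$ is injective on $O_2$. By (T2) it agrees on $\overline{O_1}$ with a homeomorphism $\tilde e$ close to the identity. Apply (T1) to $f\circ\tilde e$.
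\end{proof}

We work first at unit scale and write $L(x)=L(x,1)$. A \emph{model of accuracy $\alpha$} for $f$ on an open set $O$ is a smooth map $h\colon O\to\R^3$, with $|h-f|\le\alpha L$, that satisfies:
\begin{itemize}
\item[(M1)] $\det Dh\ge L^3/C_0$ and $|D^lh|\le C_lL$ for all $l\ge1$;
\item[(M2)] for each $\e>0$ there is $\eta>0$ such that, if $x\in O$, $A$ is affine and $|f-A|\le\eta L(x)$ on $B(x,1/\eta)$, then $|h(x)-A(x)|+|Dh(x)-DA|\le\e L(x)$.
\end{itemize}
The numbers $C_l$ and the function $\eta(\e)$ are the \emph{bounds} of the model. By quasisymmetry, $L(x)=o(|f(x)|)$ as $x\to\infty$. Hence a model on $\R^3$ is a proper local diffeomorphism, and so a diffeomorphism.

\begin{lem}\label{l7}
For every $\alpha>0$ the following statements hold.
\begin{enumerate}
\item[(1)] Each $K$-quasiconformal $f$ has a model of accuracy $\alpha$ on $\R^3$, with bounds depending only on $K$ and $\alpha$.
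\item[(2)] There is $\beta=\beta(K,\alpha)>0$ with the following property. Fix any bounds. To each model $h$ for $f$ on $\R^3$, with accuracy $\beta$ and these bounds, and to each $Z\subset\Z^3$, one can assign a model $h_Z$ of accuracy $\alpha$ on $\R^3$. Its bounds depend only on $K$, $\alpha$ and the given bounds. Moreover $h_{\Z^3}=h$, the model $h_\emptyset$ does not depend on $h$, and for fixed $f$ and $h$ the value $h_Z(x)$ depends only on $Z\cap B(x,100)$.
\end{enumerate}
\end{lem}

\begin{proof}
We prove (2). The case $Z=\emptyset$ of the construction uses no initial model and gives (1).

Let $Z_0=Z$, and obtain $Z_1,\dots,Z_8=\Z^3$ by adding the eight cosets of $(2\Z)^3$ one at a time. Fix $1=s_0>s_1>\dots>s_8=2/3$. Starting with $h$ on $Z_0+(-s_0,s_0)^3$, we construct successively a model of accuracy $\beta_j$ on $Z_j+(-s_j,s_j)^3$. The numbers $\beta=\beta_0\le\dots\le\beta_8=\alpha$ are chosen in reverse order.

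At step $j$, keep the current model $h$ on $Z_{j-1}+(-s_j,s_j)^3$. It must be extended to the cubes $z+(-s_j,s_j)^3$, $z\in Z_j\setminus Z_{j-1}$. These cubes are disjoint, so we can treat them separately. Translate $z$ to the origin and normalize in the target so that $f\in\mathcal Q$. Put
$$
O=\big(Z_{j-1}+(-s_{j-1},s_{j-1})^3\big)\cap(-2,2)^3,\qquad X=\big(Z_{j-1}+[-s_j,s_j]^3\big)\cap[-1,1]^3 .
$$
Only finitely many pairs $(X,O)$ occur. For each of them fix $\chi\in C_c^\infty(O)$ equal to $1$ on $X$. As $L\simeq1$ on $[-2,2]^3$, we can choose $\beta_{j-1}$ so that Lemma~\ref{l6} turns accuracy $\beta_{j-1}$ into accuracy $\beta_j/2$. This choice does not involve the bounds. We now give a rule that produces, from $f$ and $h|_O$, a map on $[-1,1]^3$ equal to $h$ on $X$.

Choose an affine map $A$ that minimizes
$$
\sup_{[-2,2]^3}|f-A|+\|h-A\|_{C^1(O)} .
$$
If the minimum is below a small threshold, use $A+\chi(h-A)$. By compactness of $\mathcal Q$ we then have $|DA|\lesssim1$ and $\det DA\gtrsim1$. So this map has accuracy $\beta_j$ and satisfies (M1).

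Otherwise we use compactness of the set of all pairs $(f,h|_O)$. By (M1), its closure in $\mathcal Q\times C^\infty(O)$ is compact, and Lemma~\ref{l6} gives a diffeomorphism $\tilde h_0$ for each pair $(f_0,h_0)$ in the closure. For $(f,h)$ in a neighbourhood of $(f_0,h_0)$, the map
$$
\tilde h_0+\chi(h-h_0)
$$
equals $h$ on $X$, has accuracy $\beta_j$, and satisfies (M1) uniformly on $[-1,1]^3$. Fix a finite covering by such neighbourhoods, and use the first one that contains $(f,h)$.

The new model satisfies (M2). Indeed, suppose that $f$ is very close to an affine map on a very large ball. By (M2) for the previous model, the minimum above is as small as we please. The first rule is then the one used, and its result is $C^1$-close to that affine map.

Finally, for fixed $f$, the new model near $x$ is determined by the previous model and by $Z_{j-1}$ in $x+[-4,4]^3$. After eight steps this gives the asserted locality.
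\end{proof}

\begin{proof}[Proof of Proposition~\ref{p3}]
Let $\beta=\beta(K,1)$. For each $s\in2^{\Z}$, take a model of accuracy $\beta$ for $x\mapsto f(sx)$ from Lemma~\ref{l7}(1), and define $\Phi(sx,s)$ to be its value at $x$. It remains to interpolate between consecutive scales. After rescaling, we must join $h=\Phi(\cdot,1)$ to $h'=\Phi(\cdot,1/2)$. Both are models for $f$ at unit scale, of accuracy $\beta$, with bounds depending only on $K$.

Apply Lemma~\ref{l7}(2) to both, and let $Z$ grow from $\emptyset$ to $\Z^3$ by one coset of $(300\Z)^3$ at a time. Since $h_\emptyset=h'_\emptyset$, we obtain a chain of models of accuracy $1$ from $h$ to $h'$, of fixed length and with uniform bounds. Two consecutive models $g,g'$ agree outside the balls $B(z,100)$, where $z$ runs over one coset. Hence $g^{-1}\circ g'$ restricts to a compactly supported diffeomorphism $\varphi$ of each of the disjoint balls $B(z,101)$.

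Translate these balls to the origin, and let $\mathcal D$ be the family of all the diffeomorphisms $\varphi$ that arise, for all $K$-quasiconformal $f$, together with the identity. By (M1), $\mathcal D$ is bounded in $C^2$ and the matrices $(D\varphi)^{-1}$ are uniformly bounded. So there is $\gamma>0$ such that, if two members are $\gamma$-close in $C^1$, the segment between them consists of diffeomorphisms with uniform bounds of the same kind. Choose a finite $\gamma$-net of $\mathcal D$ in the $C^1$ norm, and for each of its members an isotopy given by (T3).

If $\varphi$ is $\gamma$-close to the identity, join the identity to it by the segment. Otherwise follow the chosen isotopy to a nearby member of the net, and then the segment to $\varphi$. Doing this in all the balls gives an isotopy $\varphi_t$ of $\R^3$, and $g\circ\varphi_t$ joins $g$ to $g'$. Concatenate these paths, with fixed smooth changes of parameter that are constant near the ends of every piece. This defines $\Phi$ for $1/2\le t\le1$.

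Property (S1) follows from (M1), since $\varphi_t$ preserves the balls and has uniform $C^2$ bounds in $(x,t)$ and uniformly invertible derivative. For (S2), suppose that $f$ is very close to an affine map $A$ on a very large ball about $x$. By (M2), all the models of the chain are $C^1$-close to $A$ on $B(x,300)$, relative to $L(x)$. The diffeomorphisms $\varphi$ of the balls that contain $x$ are therefore as $C^1$-close to the identity as we please, and were joined to it by segments. Hence $D_x\Phi-DA$ and $\partial_t\Phi$ are as small as we please at $(x,t)$, relative to $L(x)$.
\end{proof}

\section{Applications and remarks}\label{s5}

We first return to the connectivity question.

\begin{proof}[Proof of Corollary~\ref{c1}]
We use the equivalent metric $\Delta(f\circ g^{-1})$. It is complete, by compactness of normalized families and lower semicontinuity of $K(\cdot)$.

The mappings with $\Delta(f)\le1$ have smoothings with common data. If $\Delta(f)$ is small, then by compactness and Liouville's theorem $f$ is close to a similarity on every ball. So (S2) gives $k_\Phi\le\omega(\Delta(f))$, where $\omega$ is nondecreasing and $\omega(s)\to0$ as $s\to0$. Choose $\e_j\downarrow0$ with $\e_1\le1$ and $\sum(\omega(\e_j)+\e_j)<\infty$.

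By Theorem~\ref{t1}, any two mappings are joined by a finite chain with steps at most $\e_1$. Let $g,g'$ be consecutive in a chain with steps at most $\e_j$. Applying Theorem~\ref{t2} to $g'\circ g^{-1}$, we join them by a chain with steps at most $\e_{j+1}$ that stays within $C(\omega(\e_j)+\e_{j+1})$ of $g$. These successive refinements define a uniformly continuous map on a dense subset of $[0,1]$, and it extends to a path.

If the two given mappings are within $\e_j$ of each other, we start at the $j$th stage. The diameter of the path then tends to zero as $j\to\infty$, which gives local path connectedness. The assertion on quasispheres follows because $f\mapsto f(\R^2)$ does not increase distances.
\end{proof}

Theorem~\ref{t3} needs only the case of Proposition~\ref{p2} in which all charts are trivial.

\begin{proof}[Proof of Theorem~\ref{t3}]
Constants here may depend on $K$. The field $Y=\log G$ is bounded, symmetric and trace free, and $\|Y\|_{\rm BMO}\le C\eta$. For a bounded open set $U$ put $Y_U=M_UY$. The structure $\exp Y_U$ is bounded and regular on $U$, with constants $k$ and $\Lambda$ that depend only on $K$. Take $\delta$ and $\theta$ from Proposition~\ref{p2}, with $\theta\le10^{-n}$. Let $\sigma$ be much smaller than $\delta$ and $\e$, and let $\eta$ be much smaller than $\sigma\theta$.

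Given $U$, consider the open set
$$
E=\Big\{x\in U:\ \sup_{0<r<d_U(x)/2}\frac1{|B(x,r)|}\int_{B(x,r)}|Y(y)-Y_U(x)|\,dy>\sigma\Big\}.
$$
On a ball $B=B(x_0,d_U(x_0)/2)$, the function $Y_U$ is within $C\eta$ of the mean of $Y$ over $3B$. The maximal theorem gives $|E\cap B|\le C\eta|B|/\sigma$, so $E$ is $\theta$-thin in $U$. On $U\setminus E$ we have $|Y-Y_U|\le\sigma$.

For $x\in E$ choose $x'\notin E$ with $|x-x'|=d_E(x)$. By \eqref{thin}, $x'\in U$ and $2d_E(x)<d_U(x')/2$. Using the ball $B(x',2d_E(x))$ we get $|Y_E(x)-Y_U(x')|\le C\sigma$. Also $|Y_U(x')-Y_U(x)|\le C\eta$. Hence $d(\exp Y_E,\exp Y_U)\le\delta$ on $E$.

Start with a ball $U_0$ about the origin that contains the support of $Y$ and is so large that $|Y_{U_0}|\le\sigma$. Iterate the passage from $U$ to $E$ to obtain $U_1,U_2,\dots$. Proposition~\ref{p2}, with $H_j=\exp Y_{U_j}$ and $g_0=\psi_j=\tau_j=\id$, gives a mapping $g$ with $d(G_g,G)\le2\e$. Since $\e$ is arbitrary, the theorem follows.
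\end{proof}

\begin{remark}
In any dimension $n\ge3$, if $K$ is close enough to $1$, then $f$ is close to a similarity on every ball, and the convolution $\Phi(x,t)=\int f(x+ty)\phi(y)\,dy$ is a smoothing. So Theorem~\ref{t1} holds in $\R^n$ for $K\le K_0(n)$, where $K_0(n)>1$. The proof of Corollary~\ref{c1} then shows that the quasiconformal group of $\R^n$ is locally path connected, and that the component of the identity consists exactly of the mappings that can be factored for every $\e$.

We do not decide whether this component is the whole group when $n\ge4$. By Theorem~\ref{t2}, it would be enough to prove Proposition~\ref{p3} in those dimensions. Our proof of it does not extend, because (T1) and (T3) fail in general in high dimensions.
\end{remark}

\end{document}
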